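\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\pH}{{}^{p}\!H}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}

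\title{The geometric Casselman--Shalika theorem for Coulomb branches of quiver gauge theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Coulomb branches of quiver gauge theories stand in for Zastava spaces and for slices in the loop Grassmannian of a Kac--Moody group. We prove the geometric Casselman--Shalika theorem for these spaces, for every symmetric Kac--Moody algebra. The Whittaker sheaf is clean, and its direct image to the space of colored divisors is the Chevalley complex of an integrable highest weight module. The Whittaker cohomology of an attracting set lies in a single degree and computes a tensor product multiplicity. At irrational level the direct image is the intersection cohomology sheaf of Bezrukavnikov, Finkelberg and Schechtman. In finite type these are theorems of Frenkel--Gaitsgory--Vilonen, Raskin and Gaitsgory.
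\end{abstract}

\section{Introduction}

\subsection{The geometric Casselman--Shalika theorem}

Let $G$ be a reductive group over $\C$. The Casselman--Shalika formula expresses unramified Whittaker functions through characters of the dual group. Its geometric form consists of several statements about the loop Grassmannian of $G$.

Frenkel, Gaitsgory and Vilonen \cite{FGV} proved that Whittaker sheaves are clean. They also proved that the cohomology of a spherical IC sheaf along a semiinfinite orbit, twisted by the Whittaker character, lies in one degree and is a tensor product multiplicity space (see also \cite{NP}). Raskin \cite{Ras} proved that the direct image of the Whittaker sheaf from the open Zastava is a Chevalley complex. Gaitsgory \cite{Gai} proved that at irrational level this direct image is a factorizable sheaf of \cite{BFS}. These results underlie the Whittaker version of the Satake equivalence and its quantum deformation.

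Dong \cite[\S1.6]{Dong} expressed the hope that the theorem extends to loop Grassmannians of quivers. The known proofs do not carry over. They use the action of the loop group, and they start from the fact that no dominant weight lies strictly below $0$. For a general quiver we have no such action, and infinitely many dominant weights lie below $0$. In this paper we prove the statements above for every quiver without loops.

\subsection{Zastava and slices of a quiver}

Let $Q$ be a finite quiver without loops, with vertex set $I$ and $q_{ii'}$ arrows from $i$ to $i'$. Let $\mathfrak g$ be the Kac--Moody algebra with Cartan matrix $(\alpha_i,\alpha_{i'})=2\delta_{ii'}-q_{ii'}-q_{i'i}$, and let $\fn$ be its negative nilpotent part. For an integral weight $\lambda$ put $\lambda_i=(\lambda,\alpha_i)$, and choose $\rho$ with all $\rho_i=1$. For dominant $\lambda$, let $V_\lambda$ be the irreducible module of highest weight $\lambda$. We write $\fn[\gamma]$ and $V_\lambda[\gamma]$ for the weight spaces of weights $-\gamma$ and $\lambda-\gamma$.

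Let $\alpha=\sum n_i\alpha_i$ with $n_i\ge0$, and put $|\alpha|=\sum n_i$. Let $\cH^\alpha$ be the space of $I$-colored effective divisors of degree $\alpha$ on $\A^1$. Braverman, Finkelberg and Nakajima \cite{BFN1,BFN2} define three affine varieties of dimension $2|\alpha|$ over it:
\[
X^\alpha\hookrightarrow \cM^\alpha_\lambda\xrightarrow{\ p\ }\sM^\alpha\longrightarrow\cH^\alpha .
\]
Here $X^\alpha$ is the Coulomb branch with no framing and $\cM^\alpha_\lambda$ is the Coulomb branch with framing $\lambda$. The variety $\sM^\alpha$ is the affine Zastava. It is the affine part of the compactified Coulomb branch, which is identified in \cite{Dong} with Mirkovi\'c's local projective space. All maps to $\cH^\alpha$ are denoted by $\varpi$.

The composition $j:X^\alpha\to\sM^\alpha$ is an open embedding, with image $\{F\neq0\}$ for a function $F$. The Zastava is a cone with vertex $o$. The fiber $\fA^\alpha_\lambda=p^{-1}(o)$ is the attracting set of \cite[\S3(viii)]{BFN2}. It replaces the intersection of a Schubert variety with a semiinfinite orbit.

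For dominant $\nu$ there is a superpotential $W_\nu$ on $X^\alpha$, given by formula (\ref{potential}) below. It extends to $\cM^\alpha_\lambda$ when $\nu-\lambda$ is dominant. The \emph{Whittaker sheaf} is the holonomic $D$-module
\[
\cE_\nu=\IC(X^\alpha)\otimes e^{W_\nu}.
\]

\subsection{Main results}

Let $C^\alpha_\lambda$ be the Chevalley complex of $\fn$ with coefficients in $V_\lambda$, spread out as a perverse sheaf on $\cH^\alpha$ (section \ref{sec:chev}).

\begin{theorem}\label{main}
Let $\lambda$ be dominant.
\begin{enumerate}
\item[a)] The Whittaker sheaf is clean: $j_!\cE_\lambda\to j_*\cE_\lambda$ is an isomorphism on $\sM^\alpha$.
\item[b)] We have $\varpi_*\cE_\lambda\cong C^\alpha_\lambda$ and $\varpi_!\cE_\lambda\cong\mathbb D C^\alpha_\lambda$. In particular
\[
H^{-k}(X^\alpha,\cE_\lambda)\cong H_k(\fn,V_\lambda)[\alpha].
\]
\end{enumerate}
\end{theorem}

Adding the defect $\gamma\cdot0$ gives a locally closed embedding $j_\gamma:X^{\alpha-\gamma}\to\sM^\alpha$ (section \ref{sec:framed}).

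\begin{theorem}\label{framed}
Let $\lambda,\eta$ be dominant. Let $m_\gamma$ be the multiplicity of $V_{\lambda+\eta-\gamma}$ in $V_\lambda\otimes V_\eta$, with $m_\gamma=0$ if $\lambda+\eta-\gamma$ is not dominant.
\begin{enumerate}
\item[a)] The space $H^k_c\big(\fA^\alpha_\lambda,\IC(\cM^\alpha_\lambda)\otimes e^{W_{\lambda+\eta}}\big)$ is zero for $k\ne0$ and has dimension $m_\alpha$ for $k=0$.
\item[b)] On $\sM^\alpha$ we have
\[
p_!\big(\IC(\cM^\alpha_\lambda)\otimes e^{W_{\lambda+\eta}}\big)\cong\bigoplus_{0\le\gamma\le\alpha}\big(j_{\gamma!}\,\cE_{\lambda+\eta-\gamma}\big)^{\oplus m_\gamma}.
\]
\end{enumerate}
\end{theorem}

Part a) is the analogue of \cite[Theorem 1]{FGV}. Part b) describes the Hecke action of $\IC(\cM_\lambda^\alpha)$ on a Whittaker sheaf. For $\eta=0$ it says that Whittaker averaging takes this IC sheaf to $j_!\cE_\lambda$.

Let $\cH^\alpha_\circ$ be the open set of divisors whose points $w_a$ are distinct and nonzero, and let $i(a)$ be the color of $w_a$. Let $\cS$ be the sign local system on $\cH^\alpha_\circ$, shifted by $|\alpha|$. The master function of \cite{SV} is
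\[
\Phi=\prod_{a<b}(w_a-w_b)^{(\alpha_{i(a)},\alpha_{i(b)})}\prod_a w_a^{-\lambda_{i(a)}} .
\]

\begin{theorem}\label{quantum}
Let $\lambda$ be dominant and $\tau\in\C\setminus\mathbb Q$. The map
\[
\varpi_!(\cE_\lambda\otimes F^{-\tau})\longrightarrow\varpi_*(\cE_\lambda\otimes F^{-\tau})
\]
is an isomorphism, and both sides are the intermediate extension of $\cS\otimes\Phi^\tau$.
\end{theorem}

This intermediate extension is the sheaf attached in \cite{BFS} to the irreducible module of highest weight $\lambda$ over the quantum group.

\subsection{Identification of the two sheaves}

We prove the two parts of theorem \ref{main} together, by induction on $|\alpha|$. Put $\mu=\lambda-\alpha$. The table lists what controls each side.

\begin{center}
\begin{tabular}{|c|c|c|}
\hline
 & $\varpi_!\cE_\lambda$ & $\mathbb DC^\alpha_\lambda$\\ \hline
on $\cH^\alpha_\circ$ & $\cS$ & $\cS$\\ \hline
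off the main diagonal & factorization & factorization\\ \hline
$\mu$ not dominant & a $\Ga$-action shifting the potential & $\mathfrak{sl}_2$-symmetry\\ \hline
$\mu$ dominant & an argument with weights & Garland--Lepowsky theorem\\ \hline
\end{tabular}
\end{center}

The loop group is replaced by Hamiltonian flows of monopole operators. These flows change the potential only by functions that are regular on $\sM^\alpha$, and they reduce cleanness to the vertex. If $\mu$ is not dominant, we insert an auxiliary marked point, after which one of the flows is a $\Ga$-action that translates the potential. If $\mu$ is dominant, a failure of cleanness would produce classes of weight $>\dim X^\alpha$ in $H^1_c(X^\alpha,\cE_\lambda)$. The induction hypothesis excludes such classes.

\subsection{Background and further directions}

To our knowledge the three theorems were not known in any infinite type. At the level of functions, Casselman--Shalika formulas for $p$-adic Kac--Moody groups were proved by Patnaik \cite{Pat} and Patnaik--Pusk\'as \cite{PP}. They contain a correction factor supported on imaginary roots. The same phenomenon in the affine Gindikin--Karpelevich formula is explained through Uhlenbeck spaces in \cite{BFK}. For the IC sheaf of the Coulomb branch no correction factor appears (corollary \ref{CS}). For large $\eta$, theorem \ref{framed}a) gives the weight multiplicities predicted in \cite[Conjecture 3.25]{BFN2}; for that conjecture in affine type $A$ see \cite{Nak}.

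Several ingredients come from elsewhere. The superpotential is that of Gaiotto and Witten, identified with the Whittaker character in finite type in \cite{BDF}. Exponential sums with such potentials in type $A_1$ are studied in \cite{LS}. The maps that add a defect, and generators of their kernels, are due to Muthiah and Weekes \cite{MW1,MW2}; we reprove what we use. Lemma \ref{hw} adapts the hyperplane section argument of \cite{MV}. Chevalley complexes on spaces of divisors are taken from \cite{SV,BG,Ras}.

We work on the finite-dimensional spaces $\sM^\alpha$ and do not define a Whittaker category on the whole loop Grassmannian of $Q$. In theorem \ref{framed} we determine the dimensions of the multiplicity spaces, but not a canonical isomorphism with $\Hom$ spaces. Quivers with loops, non-symmetric types and non-integral rational $\tau$ are not treated.

\section{Coulomb branch}

\subsection{Monopole operators}

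Fix a set $S$ with $n_i$ elements of color $i$, and let $\fS$ be its group of color preserving permutations. For $a\in S$ we abbreviate $\alpha_{i(a)},\lambda_{i(a)}$ to $\alpha_a,\lambda_a$, and similarly for other tuples indexed by $I$. The \emph{type} of $\Gamma\subset S$ is $\sum_{a\in\Gamma}\alpha_a$. Consider the Poisson algebra $\C(w_a)[u_a^{\pm1}]_{a\in S}$, in which $\{u_a,w_b\}=\delta_{ab}u_a$ and the other brackets of variables vanish. Put
\[
\zeta_{ab}=(w_b-w_a)^{q_{i(a)i(b)}-\delta_{i(a)i(b)}},\qquad\text{so that}\qquad \zeta_{ab}\zeta_{ba}=\pm(w_a-w_b)^{-(\alpha_a,\alpha_b)},
\]
\[
x_\Gamma=\prod_{a\in\Gamma}u_a\prod_{a\in\Gamma,\,b\notin\Gamma}\zeta_{ab},\qquad
y_\Gamma=\prod_{a\in\Gamma}u_a^{-1}\prod_{a\in\Gamma,\,b\notin\Gamma}\zeta_{ba}.
\]
Let $\Lambda_\beta=\cO(\cH^\beta\times\cH^{\alpha-\beta})$ for $0\le\beta\le\alpha$. For $f\in\Lambda_\beta$ and $\Gamma$ of type $\beta$, put $f_\Gamma=f(w_\Gamma,w_{S\setminus\Gamma})$. The monopole operators are the following sums over all $\Gamma$ of type $\beta$:
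\[
M^+_\beta(f)=\sum_\Gamma f_\Gamma\, x_\Gamma,\qquad M^-_{\beta}(f)=\sum_\Gamma f_\Gamma\, y_\Gamma\prod_{a\in\Gamma}w_a^{\lambda_a}.
\]

Let $\cA_\lambda=\cO(\cM^\alpha_\lambda)$ and $\cA^+=\cO(\sM^\alpha)$. We use the following known facts.

\begin{itemize}
\item[(C1)] The ring $\cA_\lambda$ is a finitely generated normal domain. Localization identifies it with the subalgebra of $\C(w)[u^{\pm1}]^{\fS}$ generated by the $M^\pm_\beta(f)$, and this is a Poisson subalgebra. See \cite[\S\S5--6]{BFN1}, \cite[Appendix A]{BFN2}, \cite{Wee}, \cite{MW1}.

\item[(C2)] Each element of $\cA_\lambda$ is uniquely a sum $\sum_\chi M_\chi(f_\chi)$, over dominant coweights $\chi\in\mathbb Z^S$, with $f_\chi\in\C[w]^{\fS_\chi}$. The element $M_\chi(f)$ involves only powers $u^{\chi'}$ with $\chi'$ conjugate to a dominant coweight $\le\chi$. Its coefficient at $u^\chi$ is $fc_\chi$ for a fixed rational function $c_\chi\ne0$. If all $\chi_a\ge0$, then $c_\chi u^\chi=\pm\prod_{k\ge1}x_{\Gamma_k}$ with $\Gamma_k=\{a:\chi_a\ge k\}$. The $M_\chi(f)$ with all $\chi_a\ge0$ span $\cA^+$. See \cite[\S6]{BFN1}, \cite[\S3(ii)]{BFN2}.

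\item[(C3)] The variety $\cM^\alpha_\lambda$ has symplectic singularities \cite{Bel}. Hence it is a finite union of locally closed symplectic leaves, and the open leaf is its smooth locus \cite{Kal}.
\end{itemize}

\begin{lemma}\label{ideals}
a) We have $\cA^+=\cA_\lambda\cap\C(w)[u]$, and this algebra is generated by the $M^+_\beta(f)$.

b) Let $U$ be an upward closed set of types. Let $J_U\subset\cA^+$ consist of the elements in which every monomial $u^\chi$ has support of type in $U$. Then $J_U$ is the ideal generated by the $M^+_\beta(f)$ with $\beta\in U$.
\end{lemma}

\begin{proof}
Let $0\ne h\in\cA_\lambda\cap\C(w)[u]$ and let $\chi$ be a maximal dominant exponent occurring in $h$. By (C2) the term of $h$ at $u^\chi$ is $f\prod_{k\ge1}x_{\Gamma_k}$ with $f\in\C[w]^{\fS_\chi}$. This ring is generated by the power sums of each color over the sets $\Gamma_k$, $k\ge0$. Let $\beta_k$ be the type of $\Gamma_k$. Then some sum of products $M_0^+(f_0)\prod_{k\ge1}M^+_{\beta_k}(f_k)$ has the same terms as $h$ on the orbit $\fS\chi$, and otherwise only lower terms. Subtract it and use induction on the dominance order. This proves a).

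For b), note that the ideal in question lies in $J_U$. If $h\in J_U$, then $\beta_1\in U$, so the subtracted element lies in the ideal. The same induction applies.
\end{proof}

Put $F=M^+_\alpha(1)=\prod_a u_a$. Since $y_\Gamma=x_{S\setminus\Gamma}/F$, we have
\[
\cA^+\subset\cA_\lambda\subset\cA^+[F^{-1}]=\cA_0=\cO(X^\alpha).
\]
These inclusions give the maps of the introduction. For a tuple $\phi=(\phi_i(z))_{i\in I}$ of monic polynomials define
\begin{equation}\label{potential}
W_\phi=\sum_{a\in S}\phi_a(w_a)\,y_{\{a\}}\in\cA_0 .
\end{equation}
For $\phi_i=z^{\nu_i}$ we write $W_\nu$. If $z^{\lambda_i}$ divides $\phi_i$ for all $i$, then $W_\phi\in\cA_\lambda$.

The substitution $u_a\mapsto w_a^{\lambda_a}u_a^{-1}\prod_{b\ne a}\zeta_{ba}/\zeta_{ab}$ exchanges $M^+_\beta(f)$ and $M^-_\beta(f)$. So it is an involution $\sigma_\lambda$ of $\cM^\alpha_\lambda$ over $\cH^\alpha$, and
\begin{equation}\label{sigma}
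\sigma_\lambda^*W_{\lambda+\eta}=W^+_\eta:=\sum_a w_a^{\eta_a}x_{\{a\}}\in\cA^+ .
\end{equation}

\subsection{Stratification by defect}

Fix $B\subset S$ of type $\beta$. Consider the substitution
\[
u_b\mapsto0\quad(b\notin B),\qquad u_a\mapsto u_a\Big/\prod_{b\notin B}\zeta_{ab}\quad(a\in B).
\]
It sends $x_\Gamma$ to the element $x_\Gamma$ formed inside $B$ if $\Gamma\subset B$, and to $0$ otherwise. So it defines a morphism $\iota_\beta:\sM^\beta\times\cH^{\alpha-\beta}\to\sM^\alpha$ over the addition of divisors. It is a Poisson map, where functions on $\cH^{\alpha-\beta}$ are central.

\begin{lemma}\label{strata}
The map $\iota_\beta$ is finite, and it is a locally closed embedding on $X^\beta\times\cH^{\alpha-\beta}$. We have
\[
\sM^\alpha=\bigsqcup_{0\le\beta\le\alpha}X^\beta\times\cH^{\alpha-\beta}.
\]
For a point $m$ of the stratum $\beta$, the type $\beta$ is the largest one for which the linear form $f\mapsto M^+_\beta(f)(m)$ is nonzero. This form is a multiple of evaluation at the image of $m$ in $\cH^\beta\times\cH^{\alpha-\beta}$.
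\end{lemma}

\begin{proof}
For $\delta\le\beta$, the ring $\cO(\cH^\delta\times\cH^{\beta-\delta})$ is generated by $\cO(\cH^\delta)$ and $\cO(\cH^\beta)$. Hence $\cO(\sM^\beta\times\cH^{\alpha-\beta})$ is generated by the image of $\iota_\beta^*$ and by $\Lambda_\beta$, so $\iota_\beta$ is finite. We have $\iota_\beta^*M^+_\beta(f)=fF$, where $F$ now refers to $\sM^\beta$. So $\iota_\beta^*$ becomes surjective after inverting $M^+_\beta(1)$. Also $\iota_\beta^*M^+_\delta(f)=0$ for $\delta\not\le\beta$. This gives the embedding, the description of the linear forms, and the disjointness of the strata.

Let $m\in\sM^\alpha$, and let $\beta$ be maximal such that some $M^+_\beta(f)$ is nonzero at $m$. For $\delta\not\le\beta$, the product $M^+_\beta(f)M^+_\delta(f')$ lies in $J_U$ with $U=\{\beta':\beta'>\beta\}$. By lemma \ref{ideals} it vanishes at $m$, so $M^+_\delta(f')(m)=0$. The kernel of $\iota_\beta^*$ is $J_U$ with $U=\{\delta:\delta\not\le\beta\}$. By lemma \ref{ideals} again, it vanishes at $m$. As $\iota_\beta$ is finite, $m$ is in its image, and $F\ne0$ at a preimage.
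\end{proof}

The component in $\cH^{\alpha-\beta}$ is the \emph{defect} of the point. The smallest stratum is a copy of $\cH^\alpha$. Its point $0=\alpha\cdot0$ is the vertex $o$.

\subsection{Factorization}

\begin{lemma}\label{factor}
a) Let $g_i\in\C(z)$ be nonzero, and restrict to divisors that avoid the zeros and poles of the $g_i$. Then $u_a\mapsto u_a/g_a(w_a)$ defines compatible automorphisms of $\sM^\alpha$ and $\cM^\alpha_\lambda$ over $\cH^\alpha$. They take $W_\phi$ to $W_{g\phi}$, multiply $F$ by a unit on the base, and fix the smallest stratum pointwise.

b) Let $\alpha=\beta+\gamma$, and let $U\subset\cH^\beta\times\cH^\gamma$ be the open set of disjoint pairs. After the \'etale base change $U\to\cH^\alpha$, we have compatible isomorphisms
\[
\sM^\alpha\cong\sM^\beta\times\sM^\gamma,\qquad\cM^\alpha_\lambda\cong\cM^\beta_\lambda\times\cM^\gamma_\lambda .
\]
Under them the potentials $W_\phi$ add, the defects add, and the functions $F$ multiply up to a unit on $U$.

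c) Over divisors that avoid $0$ we have $\cM^\alpha_\lambda=X^\alpha$.
\end{lemma}

\begin{proof}
In a), the substitution multiplies the argument $f$ of each $M^\pm_\delta(f)$ by a unit. Part c) holds because $\prod_{a\in\Gamma}w_a^{\lambda_a}$ is a unit there.

For b), write $S=B\sqcup B'$ with types $\beta,\gamma$. Use the coordinates
\begin{equation}\label{chart}
u'_a=u_a\Big/\prod_{b\in B'}\zeta_{ba}\qquad(a\in B)
\end{equation}
on the first factor, and the analogous ones on the second. The elements $y_{\{a\}}$ then agree with those formed in the factors, so the potentials add. The base change of $\Lambda_\delta$ to $U$ is the product, over $\delta=\delta'+\delta''$, of the rings $(\Lambda_{\delta'}\otimes\Lambda_{\delta''})|_U$. The elements $x_\Gamma,y_\Gamma$ are the products of the corresponding elements for $\Gamma\cap B$ and $\Gamma\cap B'$, times factors $\zeta^{\pm1}$ between $B$ and $B'$. These factors are units of the rings above. Hence the $M^\pm_\delta(f)$ span the same $\cO(U)$-module as the products $M^\pm_{\delta'}(f')M^\pm_{\delta''}(f'')$. This gives the isomorphisms. It also shows that, up to units, the linear forms of lemma \ref{strata} are tensor products. So defects add.
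\end{proof}

\subsection{Torus actions and flows}

The torus $T=\Gm^I$ rescales the $u_a$, and $M^\pm_\beta(f)$ has weight $\pm\beta$. The diagonal subgroup of $T$ acts on $W_\phi$ with weight $-1$. In particular $-W_\phi$ is a $T$-translate of $W_\phi$. The translation $w_a\mapsto w_a+t$ acts on $\sM^\alpha$ and $X^\alpha$, and preserves $F$ and $W_0$.

For any integral weight $\lambda$, put $\deg w_a=1$ and choose $\deg u_a$ so that $w_a^{\lambda_a}y_{\{a\}}$ has degree $0$. We call the resulting $\Gm$-action the \emph{rotation}. It preserves $W_\lambda$. With $\mu=\lambda-\alpha$, counting the factors of $x_\Gamma$ gives
\begin{equation}\label{degree}
\deg M^+_\beta(1)=(\lambda,\beta)-(\beta,\alpha-\beta)-\tfrac12(\beta,\beta)+|\beta|=(\mu+\rho,\beta)+\tfrac12(\beta,\beta).
\end{equation}
In particular $F$ has degree $c=(\lambda+\rho,\alpha)-\frac12(\alpha,\alpha)$.

\begin{lemma}\label{contract}
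If $\lambda$ and $\mu$ are dominant, the rotation contracts $\sM^\alpha$ to $o$. In particular $c>0$ if $\alpha\ne0$.
\end{lemma}

\begin{proof}
Write $\beta=\sum t_in_i\alpha_i$ with $0\le t_i\le1$. Since $(\alpha,\alpha_i)\ge-\mu_i$,
\[
(\beta,\beta)=\sum_it_i^2n_i(\alpha,\alpha_i)-\tfrac12\sum_{i\ne i'}(\alpha_i,\alpha_{i'})n_in_{i'}(t_i-t_{i'})^2\ge-\sum_it_i^2n_i\mu_i\ge-(\mu,\beta).
\]
So the degree (\ref{degree}) is at least $|\beta|$.
\end{proof}

Let $\xi_\beta=\{M^+_\beta(1),-\}$. This vector field acts on $\sM^\alpha$ and on $\cM^\alpha_\lambda$. It preserves the ideals $J_U$, and hence the strata.

\begin{lemma}\label{flows}
a) We have $\xi_\beta F=0$ and $\xi_\beta W_\phi\in\cA^+$.

b) On the stratum $X^\beta\times\cH^{\alpha-\beta}$, the flow of $\xi_\beta$ translates the first factor with nonzero speed and fixes the defect.

c) The local holomorphic flow $\Psi_t$ of $\xi_\beta$ on $\sM^\alpha$ lifts to the whole preimage of its domain in $\cM^\alpha_\lambda$. Moreover $W_\phi\circ\Psi_t-W_\phi$ is a holomorphic function on that domain in $\sM^\alpha$.

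d) Let $n_i>0$. Then $\xi_{\alpha_i}$ integrates to compatible $\Ga$-actions on $\sM^\alpha$, $\cM^\alpha_\lambda$ and $X^\alpha$. They fix $o$, and they preserve $F$ and the divisors of the colors other than $i$. If $\deg\phi_i-(\alpha,\alpha_i)=-1$, then $\xi_{\alpha_i}W_\phi=\pm1$.
\end{lemma}

\begin{proof}
Write $\partial_a=\partial/\partial w_a$ and $u_\Gamma=\prod_{a\in\Gamma}u_a$. Then $\{F,-\}=F\sum_a\partial_a$. This proves $\xi_\beta F=0$, since $M^+_\beta(1)$ is translation invariant. It also proves b), since $\iota_\beta$ is Poisson and $\iota_\beta^*M^+_\beta(1)=F$.

For functions $g,h$ of $w$ we have
\begin{equation}\label{bracket}
\{u_\Gamma g,\ u_a^{-1}h\}=u_\Gamma u_a^{-1}\,gh\,\Big(\partial_a\log g+\sum_{b\in\Gamma}\partial_b\log h\Big).
\end{equation}
Take $u_\Gamma g=x_\Gamma$ and $u_a^{-1}h=\phi_a(w_a)y_{\{a\}}$. If $a\notin\Gamma$, the last factor is $\sum_{b\in\Gamma}(\partial_a+\partial_b)\log\zeta_{ba}=0$. So $\xi_\beta W_\phi$ lies in $\cA_0\cap\C(w)[u]=\cA^+$. This proves a), and the second claim of c) follows by integration.

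The $\cA^+$-module $\cA_\lambda\cap F^{-1}\cA^+$ is finitely generated and stable under $\xi_\beta$. It contains all $M^\pm_\delta(f)$, so it generates $\cA_\lambda$ as an algebra. Along a flow line in $\sM^\alpha$, its generators satisfy a linear differential equation with holomorphic coefficients. Hence the flow lifts, which proves c).

For d), use the grading (\ref{degree}) for a weight with $\mu_i=-1$. Then $\deg M^+_{k\alpha_i}(1)=k^2\ge k$. The derivation $\xi_{\alpha_i}$ preserves the degree and raises the $T$-weight by $\alpha_i$. Fix $\gamma$. A monomial in the generators of $\cA^+$ of weight $\gamma+k\alpha_i$ has a bounded number of factors involving other colors. So its degree is at least $k$ minus a constant. Thus $\xi_{\alpha_i}$ is locally nilpotent on $\cA^+$, hence on $\cA^+[F^{-1}]$ and on $\cA_\lambda$. It vanishes at $o$ because it raises the weight, and it kills the $w_b$ of other colors.

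Finally let $R_{i'}(z)=\prod_{i(b)=i'}(z-w_b)$. By (\ref{bracket}),
\[
\xi_{\alpha_i}W_\phi=\sum_{i(a)=i}\partial_a\Big(\phi_i(w_a)\prod_{b\ne a}\zeta_{ab}\zeta_{ba}\Big)
=\pm\sum_{i(a)=i}\operatorname*{Res}_{z=w_a}\frac{\phi_i(z)\prod_{i'\ne i}R_{i'}(z)^{-(\alpha_i,\alpha_{i'})}}{R_i(z)^2}\,dz .
\]
The rational function is $z^{-1}+O(z^{-2})$ at infinity, so its residues add up to $1$.
\end{proof}

\subsection{The central fiber}

\begin{lemma}\label{isotropic}
For every symplectic leaf $L$ of $\cM^\alpha_\lambda$ we have $\dim\big(L\cap\varpi^{-1}(0)\big)\le\frac12\dim L$.
\end{lemma}

The proof is in the appendix. Let $\cF^\alpha=\varpi^{-1}(0)\subset X^\alpha$. It is cut out by $|\alpha|$ equations, so by lemma \ref{isotropic} it has pure dimension $|\alpha|$. By lemma \ref{strata}, the fiber of $\sM^\alpha$ over $0$ is $\bigsqcup_{\beta\le\alpha}\cF^\beta$.

\begin{lemma}\label{hw}
If $\alpha\ne0$, then $W_0$ does not vanish identically on any irreducible component of $\cF^\alpha$.
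\end{lemma}

\begin{proof}
Let $\overline Y$ be the closure in $\sM^\alpha$ of a component. It is $T$-stable, so it contains $o$. Hence $\overline Y\cap\{F=0\}$ is nonempty of dimension $|\alpha|-1$. For dimension reasons it meets some $\cF^{\alpha-\alpha_i}$. The function $FW_0=\sum_{i'}M^+_{\alpha-\alpha_{i'}}(1)$ is regular on $\sM^\alpha$. On the stratum $\alpha-\alpha_i$ it restricts to the invertible function $F$ of $X^{\alpha-\alpha_i}$. So it is not identically zero on $\overline Y$.
\end{proof}

\section{Whittaker sheaves and Chevalley complexes}

\subsection{Exponential sheaves and weights}\label{sec:exp}

By a sheaf we mean a bounded complex of algebraic $D$-modules with holonomic cohomology. We use the notation and normalizations of constructible sheaves. Thus perverse sheaves are $D$-modules, and $e^W$ and $F^{-\tau}$ are rank one local systems in degree $0$. We use the six operations, the K\"unneth formula, the left t-exactness of $f_!$ for affine $f$, and two further standard facts.

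\begin{itemize}
\item[(S1)] Let $\Ga$ or $\Gm$ act on $Y$. Suppose that the pullback of $\cK$ under the action map is $\mathcal L\boxtimes\cK$ for a nontrivial rank one local system $\mathcal L$. Then the stalks and costalks of $\cK$ at fixed points vanish, and $f_!\cK=0$ for every invariant morphism $f$. Indeed, each of these objects has the same property for a trivial action.
\item[(S2)] Let $\Gm$ contract an affine variety $Y$ to a point, and let $\cK$ be equivariant. Then $R\Gamma(Y,\cK)$ is the stalk of $\cK$ at that point, and $R\Gamma_c(Y,\cK)$ is its costalk.
\end{itemize}

To use analytic flows and weights, we lift our sheaves to $Y\times\A^1$, as in the exponential Hodge theory of \cite[\S4]{KS}. Let $s$ be the coordinate on $\A^1$. For a regular holonomic complex $N$ on $Y\times\A^1$ put
\[
\sR(N)=\mathrm{pr}_{Y!}(N\otimes e^s)=\mathrm{pr}_{Y*}(N\otimes e^s).
\]
The two direct images agree because the nearby cycles of $N\otimes e^s$ at $s=\infty$ vanish. So $\sR$ is t-exact and commutes with direct and inverse images for maps of $Y$. It takes additive convolution to external product. The stalk of $\sR(N)$ at $y$ is zero if and only if $N$ is constant on $\{y\}\times\A^1$. This last condition involves only the underlying constructible complex.

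For $f:X\to Y$ we have $f_!(\IC\otimes e^W)=\sR\big((f,W)_!\IC\big)$, and likewise for $f_*$. These \emph{lifts} are complexes of mixed Hodge modules \cite{Sai}. By the weights of $\sR(N)$ we mean the weights of those simple constituents of the $\pH^k(N)$ that $\sR$ does not kill. Since $\sR$ is exact and commutes with direct images, Saito's estimates carry over by d\'evissage. We use two of them. If a perverse $\cK$ has weights $\le d$, then $H^k_c(Y,\cK)$ has weights $\le d+k$. If $\cK$ is pure of weight $d$ and $j$ is an affine open embedding, then $j_*\cK/j_{!*}\cK$ has weights $>d$.

Lemma \ref{flows}c) has the following consequence. Let $W$ be $0$, or a potential $W_\phi\in\cA_\lambda$.

\begin{itemize}
\item[(S3)] The constructible complexes $(p,W)_!\IC$ and $(p,W)_*\IC$ on $\sM^\alpha\times\A^1$ are invariant under the local analytic isomorphisms
\[
(m,s)\mapsto\big(\Psi_t(m),\ s+(W\circ\Psi_t-W)(m)\big).
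\]
\end{itemize}
For $\lambda=0$ the map $p$ is the open embedding $j$.

\subsection{The direct image of the Whittaker sheaf}

For $\tau\in\C$ and any $\phi$ put
\[
\cE_{\phi,\tau}=\IC(X^\alpha)\otimes e^{W_\phi}\otimes F^{-\tau},\qquad\cP_{\phi,\tau}=\varpi_!\cE_{\phi,\tau}.
\]
We omit $\tau$ when it is $0$. For $x\in\A^1$, let $\lambda(x)$ be a dominant weight with $\lambda(x)_i=\operatorname{ord}_x\phi_i$. Call $x$ \emph{marked} if some $\phi_i(x)$ is zero. For general $\phi$ we remove from $\cH^\alpha_\circ$ the divisors containing a marked point. Let $j_\circ$ be the inclusion of $\cH^\alpha_\circ$, and let $\Delta=\{\alpha\cdot x\}\subset\cH^\alpha$ be the main diagonal.

By lemma \ref{factor}, the sheaves $\cP_{\phi,\tau}$ factorize. Near $\alpha\cdot x$, the sheaf $\cP_{\phi,\tau}$ is a translate of $\cP_{\lambda(x),\tau}$. For $\tau\neq0$, both statements hold up to a twist by a rank one local system.

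\begin{lemma}\label{top}
Let $Y\subset\cM^\alpha_\lambda$ be a closed $T$-stable subset of $\varpi^{-1}(0)$, and let $W_\phi\in\cA_\lambda$. Then $H^k_c(Y,\IC\otimes e^{W_\phi})=0$ for $k>0$. The same holds for $k=0$ if $W_\phi$ is nonzero on every $|\alpha|$-dimensional component of $Y$. For $\lambda=0$, both statements remain true after twisting by $F^{-\tau}$.
\end{lemma}

\begin{proof}
Hamiltonian flows show that the stalks of $\IC$ are constant along each leaf $L$. So if $L$ is not open, they lie in degrees $<-\dim L$. By lemma \ref{isotropic}, $L\cap Y$ then contributes only in negative degrees. The open leaf contributes in degrees $\le0$. Its contribution in degree $0$ comes from the components of dimension $|\alpha|$ on which the rank one local system is generically trivial. By homogeneity, $W_\phi$ is either zero or nonconstant on a component. In the second case the local system is nontrivial.
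\end{proof}

\begin{lemma}\label{perverse}
The sheaf $\cP_{\phi,\tau}$ is perverse. On $\cH^\alpha_\circ$ we have $\cP_\phi=\cS$ and $\cP_{\lambda,\tau}=\cS\otimes\Phi^\tau$.
\end{lemma}

\begin{proof}
Since $\varpi$ is affine, $\cP_{\phi,\tau}$ lies in perverse degrees $\ge0$. Its stalk at $\sum\gamma_x\cdot x$ is $\bigotimes_xR\Gamma_c(\cF^{\gamma_x},\cE_{\lambda(x),\tau})$. By lemmas \ref{top} and \ref{hw}, each factor lies in degrees $\le0$, and in degrees $\le-1$ if $x$ is unmarked and $\gamma_x\ne0$. The divisors with exactly $k$ distinct unmarked points form a set of dimension $k$. So $\cP_{\phi,\tau}$ lies in perverse degrees $\le0$.

Order the points of a divisor in $\cH^\alpha_\circ$. The fiber of $\varpi$ is then a torus with coordinates $t_a=\phi_a(w_a)y_{\{a\}}$, and $W_\phi=\sum t_a$. For $\phi_i=z^{\lambda_i}$ we have $F^{-1}=\pm\Phi\prod t_a$. The cohomology $H^\bullet_c(\Gm,t^\tau e^t)$ is one-dimensional and lies in degree $1$. The K\"unneth formula gives the result, with the sign character coming from the odd degree.
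\end{proof}

\begin{lemma}\label{weights}
Suppose that over an open set $U\subset\cH^\alpha$, the sheaf $\cP_\lambda$ has no nonzero subobject supported outside $\cH^\alpha_\circ$. Then a simple constituent of $\cP_\lambda|_U$ with support of dimension $k$ is pure of weight $2|\alpha|-k$. If $k=0$, its support is the point $0$.
\end{lemma}

\begin{proof}
Put $n=|\alpha|$. The lift of $H^1_c(\Gm,e^t)$ is the extension by zero of $\mathbb Q_{\Gm}[1]$. Its only constituent not killed by $\sR$ is the skyscraper of weight $0$. So the restriction of $\cP_\lambda$ to $\cH^\alpha_\circ$ is $\cS$, with weight $n$. By assumption, $\cP_\lambda$ embeds in $j_{\circ*}\cS$ over $U$.

Now $j_{\circ*}\cS$ is a summand of the direct image, under $\C^S\to\cH^\alpha$, of the $*$-extension of $\mathbb Q[n]$ from the complement of the hyperplanes $w_a=w_b$ and $w_a=0$. Apply the deletion--restriction exact sequence to one hyperplane at a time. It shows that the constituents of this $*$-extension are the sheaves $\mathbb Q_L[k](k-n)$, where $L$ is a flat of dimension $k$. They have weight $2n-k$, and the only flat of dimension $0$ is the origin.
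\end{proof}

\subsection{The Chevalley complex}\label{sec:chev}

Addition of divisors makes the sheaves on $\bigsqcup_\beta\cH^\beta$ a symmetric monoidal category, with product $\star$. Let $\Delta_\beta\subset\cH^\beta$ be the main diagonal. Put
\[
\underline\fn=\bigoplus_\beta\fn[\beta]\otimes\C_{\Delta_\beta},\qquad
\underline V_\phi=\mathop{\bigstar}_{x\text{ marked}}\ \bigoplus_\gamma V_{\lambda(x)}[\gamma]\otimes\C_{\{\gamma\cdot x\}}.
\]
Restriction to the diagonal, followed by the bracket, makes $\underline\fn$ a Lie algebra. Restriction to the marked points, followed by the action, makes $\underline V_\phi$ a module over it. Let $C_\phi$ be the homological Chevalley complex. It has the term $\bigwedge^k\underline\fn\star\underline V_\phi$ in degree $-k$. Let $C^\alpha_\phi$ be its component on $\cH^\alpha$, and put $\Upsilon_\phi=\mathbb DC^\alpha_\phi$.

The $k$-th term is a summand of a finite direct image of constant sheaves on $\A^k$. So its shift by $k$ is a semisimple self-dual perverse sheaf, whose constituents have support of dimension $k$. Hence $C^\alpha_\phi$ and $\Upsilon_\phi$ are perverse. They factorize, and they restrict to $\cS$ on $\cH^\alpha_\circ$. Near $\alpha\cdot x$ they depend only on $\lambda(x)$. The stalk of $C^\alpha_\lambda$ at $0$ computes $H_\bullet(\fn,V_\lambda)[\alpha]$. The multiplicity of the skyscraper $\C_{\{0\}}$ in $\Upsilon_\lambda$ is $\dim V_\lambda[\alpha]$.

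\begin{lemma}\label{kostant}
Let $\alpha\ne0$ and $\mu=\lambda-\alpha$. Let $Z=\{0\}$, or let $Z=\Delta$ with $\lambda=0$ and $|\alpha|\ge2$. Then either the $!$-restriction of $\Upsilon_\lambda$ to $Z$ vanishes, or $\Upsilon_\lambda$ has no constituent supported in $Z$. If $\mu$ is dominant, the first alternative holds.
\end{lemma}

\begin{proof}
Suppose the $!$-restriction is nonzero. Then $H_\bullet(\fn,V_\lambda)[\alpha]\ne0$; for $Z=\Delta$ we use translation invariance here. By the theorem of Garland and Lepowsky \cite{GL}, $\mu+\rho$ is conjugate to $\lambda+\rho$ under the Weyl group. So $\mu$ is not dominant, and $(\mu+\rho,\mu+\rho)=(\lambda+\rho,\lambda+\rho)$. By \cite[Proposition 11.4]{Kac}, $V_\lambda[\alpha]=0$. If $\lambda=0$ and $|\alpha|\ge2$, then $(\alpha,\alpha)=2|\alpha|>2$, so also $\fn[\alpha]=0$. These two spaces account for all constituents supported in $Z$.
\end{proof}

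Fix $i\in I$, and let $\pi:\cH^\alpha\to\cH^{\alpha-n_i\alpha_i}$ forget the points of color $i$.

\begin{lemma}\label{sl2}
If $\deg\phi_i-(\alpha,\alpha_i)=-1$, then the class of $\pi_!\Upsilon_\phi$ in the Grothendieck group is zero.
\end{lemma}

\begin{proof}
By duality we may consider $\pi_*C^\alpha_\phi$. Write $\fn=\fn[\alpha_i]\oplus\mathfrak u$, where $\mathfrak u$ is the sum of the other root spaces. The $i$-th subalgebra $\mathfrak{sl}_2$ acts integrably on $\mathfrak u$ and on each $V_{\lambda(x)}$.

The functor $\pi_*$ is monoidal. It sends $\C_{\Delta_{\alpha_i}}$ to the unit object. Every other diagonal $\Delta_\beta$ is mapped isomorphically to a diagonal that depends only on $\beta$ modulo $\alpha_i$. Let $\cG_k$ be the component of $\pi_*(\bigwedge^k\underline{\mathfrak u}\star\underline V_\phi)$ on $\cH^{\alpha-n_i\alpha_i}$, summed over all degrees in the color $i$. Then $\mathfrak{sl}_2$ acts integrably on $\cG_k$. The part coming from $\cH^\alpha$ has weight $-1$, and the part coming from $\cH^{\alpha-\alpha_i}$ has weight $1$. Hence
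\[
[\pi_*C^\alpha_\phi]=\sum_k(-1)^k\big([(\cG_k)_{-1}]-[(\cG_k)_{1}]\big)=0.\qedhere
\]
\end{proof}

\section{Identification of $\cP_\phi$ and $\Upsilon_\phi$}\label{sec:ident}

We prove the following two statements for all $\phi$, by induction on $|\alpha|$. The case $\alpha=0$ is trivial.

\begin{itemize}
\item[(A)] The stalks of $j_*\cE_\phi$ vanish outside $X^\alpha$.
\item[(B)] The sheaves $\cP_\phi$ and $\Upsilon_\phi$ have no nonzero subobjects supported outside $\cH^\alpha_\circ$, and they coincide as subobjects of $j_{\circ*}\cS$.
\end{itemize}

The last assertion makes sense because the automorphisms of $\cS$ are scalars. Both statements are \'etale local on $\cH^\alpha$ and are stable under external products. They imply theorem \ref{main}: the statement on $\varpi_*$ follows by duality, since $-W_\lambda$ is a $T$-translate of $W_\lambda$, and the statement on cohomology follows from (S2).

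\subsection{Theorem \ref{main} reduces to the main diagonal}

\begin{lemma}\label{reduce}
Statement (B) holds on $\cH^\alpha\setminus\Delta$. Statement (A) holds on $\sM^\alpha\setminus\Delta$, where $\Delta$ is viewed inside the smallest stratum.
\end{lemma}

\begin{proof}
A divisor outside $\Delta$ is a sum of two disjoint nonzero divisors. So both statements hold over $\cH^\alpha\setminus\Delta$, by factorization and induction.

It remains to prove (A) at a point $m$ over $\Delta$ that lies in a stratum $\beta$ with $0<\beta<\alpha$. By lemma \ref{flows}b), the flow of $\xi_\beta$ moves the part of degree $\beta$ of the divisor away from the defect. So $\varpi(\Psi_t(m))\notin\Delta$ for small $t\ne0$, and the stalk of $j_*\cE_\phi$ at $\Psi_t(m)$ is zero. This means that the lift $(j,W_\phi)_*\IC$ is constant on $\{\Psi_t(m)\}\times\A^1$. By (S3) it is constant on $\{m\}\times\A^1$. So the stalk at $m$ is zero too.
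\end{proof}

Near a point of $\Delta$, lemma \ref{factor}a) and a translation replace $\phi$ by $(z^{\lambda_i})$. So it suffices to prove (A) at $o$ and (B) near $0$ for the potentials $W_\lambda$. We first treat $\lambda=0$, and put $Z=\Delta$. This case gives (A) and (B) at all unmarked points of $\Delta$. We then treat the other $\lambda$, and put $Z=\{0\}$. In both cases (A) and (B) are known outside $Z$. Put $\mu=\lambda-\alpha$.

\subsection{The case where $\mu$ is not dominant}

Choose $i$ with $\mu_i<0$; then $n_i>0$. We add an auxiliary marked point at $1$ by setting
\begin{equation}\label{aux}
\phi_i=z^{\lambda_i}(z-1)^{-1-\mu_i},\qquad\phi_{i'}=z^{\lambda_{i'}}\quad(i'\ne i).
\end{equation}
Then $\deg\phi_i-(\alpha,\alpha_i)=-1$. Over divisors avoiding $1$, lemma \ref{factor}a) identifies $W_\phi$ with $W_\lambda$. The next lemma does not use the induction hypothesis.

\begin{lemma}\label{Ga}
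Let $\tau\in\C$.

a) The stalk of $j_*\cE_{\lambda,\tau}$ at $o$ is zero.

b) We have $\pi_!\cP_{\phi,\tau}=0$.

c) Suppose $\pi|_Z$ is a closed embedding. This holds unless $Z=\Delta$ and $\alpha=n_i\alpha_i$. Then near $0$, the sheaf $\cP_{\lambda,\tau}$ has no nonzero subobject supported on $Z$.
\end{lemma}

\begin{proof}
By lemma \ref{flows}d), there is a $\Ga$-action that sends $W_\phi$ to $W_\phi\pm t$, fixes $o$, and preserves $F$ and $\pi\circ\varpi$. So a) and b) follow from (S1).

For c), let $\cK$ be the largest subobject of $\cP_{\phi,\tau}$ supported on $Z$. The map $\pi$ is affine, so $\pH^0\pi_!\cK$ embeds in $\pH^0\pi_!\cP_{\phi,\tau}=0$. Since $\pi|_Z$ is a closed embedding, $\cK=0$. The formation of $\cK$ commutes with restriction to open sets.
\end{proof}

Part a) gives (A). We now prove (B).

\emph{Step 1: the classes of $\cP_\lambda$ and $\Upsilon_\lambda$ agree near $0$, if $\alpha\ne n_i\alpha_i$.} By lemma \ref{reduce}, the class $[\cP_\phi]-[\Upsilon_\phi]$ is a combination of simple objects supported on $\Delta$. By lemmas \ref{Ga}b) and \ref{sl2}, it is killed by $\pi_!$. Since $\pi$ embeds $\Delta$, the class is zero.

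\emph{Step 2: the case $\alpha=n\alpha_i$.} By \cite[Theorem 3.1]{BFN2}, $X^\alpha$ consists of the pairs $(R,P)$ with $R$ monic of degree $n$ and $P$ a unit of $\C[z]/(R)$. In our coordinates $P(w_a)=u_a^{-1}$, and $W_\lambda$ is the sum of the residues of $z^{\lambda_i}P/R$. So
\[
\cF^\alpha=\{p_0+\dots+p_{n-1}z^{n-1}:p_0\ne0\},\qquad W_\lambda|_{\cF^\alpha}=p_{n-1-\lambda_i},
\]
where $p_k=0$ for $k<0$. The stalk of $\cP_\lambda$ at $0$ therefore has Euler characteristic $0$ for $n\le\lambda_i$ and $-1$ for $n=\lambda_i+1$. It vanishes for $n>\lambda_i+1$. The stalk of $\Upsilon_\lambda$ has Euler characteristic $\dim V_\lambda[n\alpha_i]-\dim V_\lambda[(n-1)\alpha_i]$, which is the same number. So if $Z=\{0\}$, the two classes agree.

Suppose $\lambda=0$. By the calculation above and by factorization, $\cP_0$ is the extension by zero of the shifted sign local system from the set of reduced divisors. So is $\Upsilon_0\cong\bigwedge^n\C_{\Delta_{\alpha_i}}[n]$, which is simple. This proves (B) when $\lambda=0$ and $\alpha=n\alpha_i$.

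\emph{Step 3: conclusion in the remaining cases.} We work near $0$. Let $h$ be the inclusion of the complement of $Z$, and let $\cK=h^*\cP_\lambda=h^*\Upsilon_\lambda$. By lemma \ref{Ga}c),
\[
h_{!*}\cK\subset\cP_\lambda\subset\pH^0h_*\cK .
\]
By lemma \ref{kostant}, $\Upsilon_\lambda$ is one of the two outer terms. So one of $\cP_\lambda,\Upsilon_\lambda$ contains the other. They have the same class by steps 1 and 2, so they are equal. This proves (B).

\subsection{The case where $\mu$ is dominant}

If $\lambda=0$, translations identify each of our spaces with the product of $\A^1$ and the slice $\sum_aw_a=0$. The sheaves are pulled back from the slices, and the rotation preserves the slices. In this case we replace all spaces by their slices, and shift the sheaves so that they remain perverse. This lowers all dimensions and weights by $1$.

In both cases we now write $X,\sM,\cH,\cE,\cP$, and put $d=\dim X$. The sheaf $\cE$ is pure of weight $d$. Statement (A) holds outside $o$, and (B) holds outside $0$.

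\begin{lemma}\label{bound}
The space $H^1_c(X,\cE)$ has weights $\le d$.
\end{lemma}

\begin{proof}
This space is $H^1_c(\cH,\cP)$, and $\cP$ is perverse. Constituents of $\cP$ supported at $0$ have no cohomology in degree $1$. By (B) and lemma \ref{weights}, every other constituent has weight $\le d-1$. So its $H^1_c$ has weights $\le d$.
\end{proof}

Let $K$ and $K'$ be the kernel and cokernel of $j_!\cE\to j_*\cE$. They are supported at $o$, so we regard them as vector spaces. The space $K'=j_*\cE/j_{!*}\cE$ has weights $>d$.

By lemma \ref{contract}, the rotation contracts $\sM$ to $o$, and it preserves the potential. By (S2), $R\Gamma_c(\sM,j_*\cE)$ is the costalk of $j_*\cE$ at $o$, which is zero. The triangle of the map $j_!\cE\to j_*\cE$ then gives
\[
H^0_c(X,\cE)\cong K,\qquad H^1_c(X,\cE)\cong K',\qquad H^k_c(X,\cE)=0\quad(k\ne0,1).
\]
These isomorphisms come from morphisms of lifts, so they respect weights. Lemma \ref{bound} forces $K'=0$. The space $K$ is dual to the space $K'$ for the potential $-W_\lambda$, which is a $T$-translate of $W_\lambda$. So $K=0$ as well. This proves (A).

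It follows that $R\Gamma_c(\cH,\cP)=0$. By (S2), the costalk of $\cP$ at $0$ vanishes. Returning to the original spaces, the $!$-restriction of $\cP_\lambda$ to $Z$ vanishes. By lemma \ref{kostant} the same holds for $\Upsilon_\lambda$. So both sheaves are the $*$-extension of their common restriction to the complement of $Z$. This proves (B), and completes the proof of theorem \ref{main}.\qed

\subsection{The Casselman--Shalika formula}

\begin{cor}\label{CS}
The weights of $H^\bullet_c(\cF^\alpha,\cE_\lambda)$ are even, and
\[
\sum_{\alpha,k,r}(-1)^k\dim\mathrm{gr}_{2r}H^k_c(\cF^\alpha,\cE_\lambda)\ q^{\,r-|\alpha|}\,e^{\lambda-\alpha}
=\prod_{\beta>0}\big(1-q^{-1}e^{-\beta}\big)^{\dim\fn[\beta]}\ \ch V_\lambda ,
\]
where $\mathrm{gr}$ refers to the weight filtration.
\end{cor}

\begin{proof}
The cohomology is the stalk of $\cP_\lambda\cong\Upsilon_\lambda$ at $0$. Consider the constituents with support of dimension $k$. Their stalks lie in degree $-k$ and have total dimension $\dim(\bigwedge^k\fn\otimes V_\lambda)[\alpha]$. By the proof of lemma \ref{weights}, these stalks have weight $2|\alpha|-2k$.
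\end{proof}

\section{Quiver gauge theory with framing}\label{sec:framed}

\subsection{Restriction to the strata}

Let $\alpha=\beta+\gamma$. Put $Y_\gamma=\iota_\beta(X^\beta\times\{\gamma\cdot0\})$. By lemma \ref{factor}b),c), every point in the image of $p$ has its defect at $0$. So this image lies in the union of the $Y_\gamma$. In particular, $\fA^\alpha_\lambda=p^{-1}(o)$ is the common zero set of the $M^+_\delta(f)$ with $\delta>0$. This is the zero set of all functions of positive $T$-weight, that is, the attracting set.

Let $Y'_\gamma\subset Y_\gamma$ be the open set where the divisor of the point of $X^\beta$ avoids $0$. In the chart of lemma \ref{factor}b), it is an open part of $X^\beta\times\{o\}$. Let $u^\beta_a$ be the coordinates of $X^\beta$ used in $\iota_\beta$. On $Y'_\gamma$, the coordinates (\ref{chart}) are
\[
u'_a=u^\beta_a\Big/\prod_{b\notin B}\zeta_{ab}\zeta_{ba}=\pm\, u_a^\beta\,w_a^{(\gamma,\alpha_a)} .
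\]
The sign depends only on the color of $a$. We absorb it into an element of $T$, and so define $j_\gamma:X^\beta\xrightarrow{\sim}Y_\gamma\subset\sM^\alpha$. The potential $W_\nu$ on the first factor of the chart then becomes $W_{\nu-\gamma}$ on $X^\beta$.

Let $W$ be either $W_{\lambda+\eta}$ or $0$, and accordingly let $W'$ be $W_{\lambda+\eta-\gamma}$ or $0$. Put
\[
\cG=p_!\big(\IC(\cM^\alpha_\lambda)\otimes e^W\big),\qquad A^\gamma(W)=R\Gamma_c\big(\fA^\gamma_\lambda,\IC(\cM^\gamma_\lambda)\otimes e^W\big).
\]

\begin{lemma}\label{restrict}
If $W=W_{\lambda+\eta}$ and $\lambda+\eta-\gamma$ is not dominant, then $A^\gamma(W)=0$ and $j_\gamma^*\cG=0$. In all other cases,
\[
\pH^k(j_\gamma^*\cG)\cong H^k\big(A^\gamma(W)\big)\otimes\IC(X^\beta)\otimes e^{W'} .
\]
\end{lemma}

\begin{proof}
By factorization, the restriction of $\cG$ to $Y'_\gamma$ is $A^\gamma(W)\otimes\IC\otimes e^{W'}$.

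Let $N$ be the restriction of the lift $(p,W)_!\IC$ to $Y_\gamma\times\A^1$. By (S3), each $\pH^k(N)$ is invariant under the flow of $\xi_\beta$. It has finitely many simple constituents, so their supports are invariant too. By lemma \ref{flows}b), no flow line stays inside $Y_\gamma\setminus Y'_\gamma$. So no constituent is supported over this set, and $\pH^k(N)$ is the intermediate extension of its restriction to $Y'_\gamma\times\A^1$. Applying $\sR$, we see that $\pH^k(j_\gamma^*\cG)$ is the intermediate extension of its restriction to $Y'_\gamma$. This gives the formula when $W'$ is regular on $X^\beta$.

Suppose $(\lambda+\eta-\gamma)_i<0$. Define $\phi$ by (\ref{aux}), with $\lambda+\eta$ in place of $\lambda$ and $\gamma$ in place of $\alpha$. The $\Ga$-action of lemma \ref{flows}d) fixes $o$, so it preserves $\fA^\gamma_\lambda$. It translates $W_\phi$. By (S1), $R\Gamma_c(\fA^\gamma_\lambda,\IC\otimes e^{W_\phi})=0$. By lemma \ref{factor}a), this complex is $A^\gamma(W)$. Hence also $j_\gamma^*\cG=0$.
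\end{proof}

\subsection{Proof of theorem \ref{framed}}

\emph{Step 1: decomposition.} Take $W=W_{\lambda+\eta}$. The map $j_\gamma$ is the composition of $X^\beta\subset\sM^\beta$ with a finite map. By lemma \ref{restrict} and theorem \ref{main}a), we have $j_{\gamma!}j_\gamma^*\cG=j_{\gamma*}j_\gamma^*\cG$. The $Y_\gamma$ are disjoint, and $\cG$ has zero stalks outside their union. So the adjunction map
\[
\cG\longrightarrow\bigoplus_\gamma j_{\gamma*}j_\gamma^*\cG
\]
is an isomorphism on all stalks, hence an isomorphism.

The summand for $\gamma=\alpha$ is $A^\alpha(W)$, placed at $o$. Since $p$ is affine, $\cG$ lies in perverse degrees $\ge0$, and so $A^\alpha(W)$ lies in degrees $\ge0$. By lemma \ref{top} it lies in degrees $\le0$. This argument applies to every $\alpha$. So each $A^\gamma(W)$ is a vector space in degree $0$. Let $c_\gamma(\eta)$ be its dimension. Then
\begin{equation}\label{decomp}
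\cG\cong\bigoplus_\gamma\big(j_{\gamma!}\,\cE_{\lambda+\eta-\gamma}\big)^{\oplus c_\gamma(\eta)} .
\end{equation}
It remains to prove that $c_\gamma(\eta)=m_\gamma$.

\emph{Step 2: the case $\eta=0$.} Clearly $c_0(0)=1$. Let $\gamma\ne0$, and let $Y$ be a component of $\fA^\gamma_\lambda$ of dimension $|\gamma|$. All $M^-_\delta(f)$ with $\delta>0$ vanish on $\sigma_\lambda(Y)$. By (C1), $p$ is a closed embedding on $\sigma_\lambda(Y)$. Its image is an irreducible closed subset of dimension $|\gamma|$ in $\bigsqcup_{\delta\le\gamma}\cF^\delta$. So the image contains a component of $\cF^\gamma$. By lemma \ref{hw}, the function $W^+_0=\sigma_0^*W_0$ is nonzero on that component. By (\ref{sigma}), $W_\lambda$ is nonzero on $Y$. Lemma \ref{top} now gives $c_\gamma(0)=0$.

\emph{Step 3: characters.} We compute in two ways the multiplicity of $\C_{\{0\}}$ in the class of $\varpi_!\cG$. By (\ref{decomp}) and theorem \ref{main}b), it is
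\[
\sum_\gamma c_\gamma(\eta)\dim V_{\lambda+\eta-\gamma}[\alpha-\gamma].
\]
On the other hand, (\ref{sigma}) and the projection formula give $\varpi_!\cG\cong\varpi_!\big(p_!\IC\otimes e^{W^+_\eta}\big)$. Let $b_\gamma$ be the Euler characteristic of $A^\gamma(0)$. By lemma \ref{restrict} with $W=0$,
\[
[p_!\IC]=\sum_\gamma b_\gamma\,[j_{\gamma!}\IC(X^{\alpha-\gamma})].
\]
The restriction of $W^+_\eta$ to $Y_\gamma$ is a $T$-translate of the function $W^+_\eta=\sigma_0^*W_\eta$ on $X^{\alpha-\gamma}$. By theorem \ref{main}b), the multiplicity is therefore $\sum_\gamma b_\gamma\dim V_\eta[\alpha-\gamma]$. Summing over $\alpha$, we obtain
\[
\sum_\gamma c_\gamma(\eta)\ch V_{\lambda+\eta-\gamma}=\Big(\sum_\gamma b_\gamma e^{\lambda-\gamma}\Big)\ch V_\eta .
\]
The numbers $b_\gamma$ do not depend on $\eta$. Taking $\eta=0$ and using step 2, we find $\sum_\gamma b_\gamma e^{\lambda-\gamma}=\ch V_\lambda$. So the right hand side is the character of $V_\lambda\otimes V_\eta$. This module is completely reducible \cite[Theorem 10.7]{Kac}, and irreducible characters are unitriangular. Hence $c_\gamma(\eta)=m_\gamma$.\qed

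\section{Irrational level}

In this section $\tau\notin\mathbb Q$.

\begin{lemma}\label{nosub}
The sheaf $\cP_{\phi,\tau}$ has no nonzero subobject supported outside $\cH^\alpha_\circ$.
\end{lemma}

\begin{proof}
The statement is \'etale local. It is stable under external products and under twists by rank one local systems. So we may use induction on $|\alpha|$, exactly as in section \ref{sec:ident}. It remains to exclude subobjects of $\cP_{\lambda,\tau}$ supported on $Z$, near $0$. Here $Z=\Delta$ for $\lambda=0$, and $Z=\{0\}$ otherwise. If $\lambda=0$ and $\alpha$ is a simple root, then $\cP_{\lambda,\tau}$ is a shifted local system on $\A^1$ and the lemma is clear. We exclude this case.

The rotation preserves $W_\lambda$ and acts on $F$ with degree $c$. If $c\ne0$, then $c\tau\notin\mathbb Z$. By (S1), the costalk of $\cP_{\lambda,\tau}$ at $0$ vanishes. For $\lambda=0$, translation gives the same at every point of $\Delta$. So there is no subobject supported on $Z$.

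If $c=0$, then by lemma \ref{contract} we have $\mu_i<0$ for some $i$. For $\lambda=0$ and $\alpha=n\alpha_i$ we would have $c=n-n^2$, hence $n=1$, which we excluded. So lemma \ref{Ga}c) applies.
\end{proof}

\begin{proof}[Proof of theorem \ref{quantum}]
The sheaf $\varpi_*\cE_{\lambda,\tau}$ is dual to $\cP_{\lambda,-\tau}$. By lemmas \ref{perverse} and \ref{nosub}, it is perverse and has no nonzero quotient supported outside $\cH^\alpha_\circ$.

The map $H^\bullet_c(\Gm,t^\tau e^t)\to H^\bullet(\Gm,t^\tau e^t)$ is an isomorphism for $\tau\notin\mathbb Z$. In the coordinates of lemma \ref{perverse}, this shows that $\cP_{\lambda,\tau}\to\varpi_*\cE_{\lambda,\tau}$ is an isomorphism over $\cH^\alpha_\circ$. Its kernel is a subobject of the source, and its cokernel is a quotient of the target. Both are supported outside $\cH^\alpha_\circ$, so both vanish. The resulting perverse sheaf has neither subobjects nor quotients supported there. So it is the intermediate extension of $\cS\otimes\Phi^\tau$.
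\end{proof}

\section{Appendix: Proof of lemma \ref{isotropic}}

Let $Y\subset L\cap\varpi^{-1}(0)$ be an irreducible subvariety. We show that the symplectic form $\omega_L$ vanishes on $Y$.

Choose a smooth point of $Y$. By Weinstein's splitting theorem, an analytic neighborhood of this point in $\cM^\alpha_\lambda$ is a Poisson product $L'\times N$. Here $L'$ is a ball in $L$, and $N$ is a Poisson germ with base point $n_0$. The usual proof uses only Hamiltonian flows, so it applies to singular analytic spaces; see \cite[Theorem 2.3]{Kal} for the formal version. Choose coordinates on $L'$, centered at our point, in which $Y$ is a linear subspace.

The open set $\cM_\circ=\varpi^{-1}(\cH^\alpha_\circ)$ is dense and smooth. After ordering the points of the divisor, its symplectic form is $\omega=\pm\sum_adw_a\wedge d\log u_a$. Choose a holomorphic arc $(v(t),n(t))$ that starts at $(0,n_0)$ and lies in $\cM_\circ$ for $t\ne0$. For $y\in Y$ near our point, put
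\[
\psi(y,t)=(y+v(t),\,n(t)).
\]
The preimage under $\psi$ of the complement of $\cM_\circ$ is a hypersurface containing $\{t=0\}$. Near a general point $(y,0)$ it is equal to $\{t=0\}$. We work near such a point.

Replace $t$ by a suitable power of $t$. The functions $w_a$ then become single-valued. They are bounded, hence holomorphic, and they vanish at $t=0$ because $\varpi(Y)=0$. The functions $u_a$ become meromorphic, with no zeros or poles for $t\ne0$. So $u_a=t^{k_a}g_a$ with $g_a$ holomorphic and invertible.

Restrict $\psi^*\omega$ to the slice $Y\times\{t\}$, for $t\ne0$. On the one hand it equals $\pm\sum_adw_a\wedge d\log g_a$, which tends to $0$ as $t\to0$. On the other hand $\omega=\omega_L+\omega_N$, and $n(t)$ is constant on the slice. So the restriction is the pullback of $\omega_L$ under $y\mapsto y+v(t)$, which tends to $\omega_L|_Y$. Hence $\omega_L$ vanishes on $Y$, and $\dim Y\le\frac12\dim L$.\qed

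\end{document}
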